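\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb{P}}
\newcommand\A{\mathbb{A}}
\newcommand\FF{\mathbb{F}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\kk{\mathbf{k}}
\newcommand\cL{\mathcal{L}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cU{\mathcal{U}}
\newcommand\tD{\widetilde{\Delta}}
\DeclareMathOperator{\IC}{IC}
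\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Rational points on conic bundles over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G05, Secondary 14M22, 14F22}

\begin{abstract}
We prove that rational points are potentially dense on every conic bundle over a projective space over a global function field, with no restriction on the dimension or on the discriminant. The same holds for quadric bundles and Severi--Brauer bundles over unirational varieties. The main ingredient is a stability theorem, in a linear range, for the intersection cohomology of certain finite covers of spaces of curves in $\PP^n$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Throughout, $K$ denotes a global function field, and $p$ its characteristic.

\subsection{Potential density}

Rationally connected varieties are expected to have many rational points once the ground field is slightly enlarged \cite{HT, Has, Cam}.

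\begin{definition}
A geometrically integral $K$-variety $X$ is \emph{potentially dense} if $X(K')$ is Zariski dense in $X_{K'}$ for some finite extension $K'/K$.
\end{definition}

Geometrically unirational varieties are potentially dense. Conic bundles over $\PP^2$ are a basic test case beyond these. General ones with discriminant of large degree are not stably rational \cite{HKT}, are not birational to Calabi--Yau pairs \cite{Kol}, and are expected not to be unirational.

Over number fields, the potential density of such conic bundles is known under Schinzel's hypothesis \cite{CTS, Wit}. Over $\FF_q(t)$ with $q$ fixed, Sawin and Shusterman \cite{SS1, SS2} proved that hypothesis for twin primes and for quadratic polynomials, for suitable $q$. These cases do not reach discriminants of large degree. The results of Tian and Xu \cite{TX} apply to separably rationally connected varieties over $K$ with a smooth model, but concern zero-cycles.

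The difficulty can be seen geometrically. Write $K=\FF_q(B)$. A $K$-point of $X$ is a section of a model over $B$. Over $\overline{\FF}_q$ there are plenty of sections, and the Lang--Weil estimate gives points on each of their moduli spaces over a large finite field. However, this field may grow with the degree of the sections. Density requires sections of unbounded degree over a single finite field.

\subsection{Main result and new examples of potentially dense varieties}

We settle the problem for conic bundles in every dimension.

\begin{thm}\label{thm:main}
Let $X\to Z$ be a dominant morphism of geometrically integral $K$-varieties. Assume that
\begin{enumerate}
\item $Z$ is geometrically unirational;
\item the generic fiber is a product of Severi--Brauer varieties and smooth quadrics of positive dimension.
\end{enumerate}
Then $X$ is potentially dense. In particular, every conic bundle over $\PP^n_K$ with smooth generic fiber is potentially dense.
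\end{thm}

For example, the theorem applies to hypersurfaces of bidegree $(a,2)$ in $\PP^n\times\PP^r$, $r\ge2$, with smooth generic fiber over $\PP^n$, however large $a$ is. It is a consequence of the following result on the specialization of Brauer classes, a problem going back to Serre \cite{Ser}.

\begin{thm}\label{thm:brauer}
Let $\alpha_1,\dots,\alpha_r\in\Br K(\PP^n)$ with $n\ge 1$, and let $\epsilon>0$. There is a finite extension $K'/K$, with constant field $\FF_Q$, such that:
\begin{enumerate}
\item the points of $\PP^n(K')$ at which all $\alpha_j$ are defined and vanish are Zariski dense;
\item if all $\alpha_j$ have order prime to $p$, then for $d\gg0$ at least $Q^{(n+1-\epsilon)d}$ of these points have height at most $d$.
\end{enumerate}
\end{thm}

Here the height of a point is the degree of the corresponding morphism from a curve to $\PP^n$. The number of all points of height at most $d$ has order $Q^{(n+1)d}$. Both theorems are proved in Section \ref{sec:points}.

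\begin{remark}
Potential density for arbitrary separably rationally connected varieties over $K$ is not proved here. Our argument uses that a conic over $K$ has a point as soon as finitely many residues vanish.
\end{remark}

\subsection{The method}

The classes $\alpha_j$ ramify along a divisor $\Delta\subset\PP^n\times B$, and their residues are split by a cover $\tD$. A general section $x$ of $\PP^n\times B$ meets $\Delta$ in finitely many points. The ways of lifting all these points to $\tD$ form a finite cover of a projective space of sections. We show that the intersection cohomology of this cover in degree $i$ has dimension at most $c^{i+1}$, with $c$ independent of the degree of $x$; see Corollary \ref{cor:betti}. The trace formula then gives points over a fixed finite field.

This way of counting is due to Ellenberg, Venkatesh and Westerland \cite{EVW}; see \cite{DLTT} for its use on quartic del Pezzo surfaces. Stabilizing a space of curves by attaching a rational curve goes back to Segal \cite{Seg}. For complex rationally connected varieties the limit is known \cite{Ber}, but counting points requires a range, and requires it in characteristic $p$.

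We obtain the range by showing that attaching one line is injective on intersection cohomology (Theorem \ref{thm:stability}). To detect a class of degree $i$, we attach lines at $i+1$ points, in the spirit of \cite{CEF}. Near a section with base points of high order at all of them, a monodromy calculation shows that the failure of injectivity costs one cohomological degree at each point. The Lefschetz theorem and weights turn this into a global statement. The maps between intersection complexes that we use are those of \cite{BBFGK}, constructed through weights as in \cite{Web}.

\subsection{Notations}

Let $\kk=\overline{\FF}_q$, and fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb{C}$. Sheaves have $\Ql$-coefficients, and their cohomology is taken over $\kk$. All our sheaves are defined over finite fields, and weights are as in \cite[5.1]{BBD}. We write $b(A)$ for the sum of the Betti numbers of a complex $A$ on a projective variety.

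\section{Basic definitions}

\subsection{Intersection complexes}

Let $\Pi$ be a smooth irreducible variety of dimension $N$. We call a complex $A$ on $\Pi$ \emph{normalized perverse} if $A[N]$ is perverse. A \emph{permutation local system} is the sheaf of functions on the fibers of a finite \'etale cover of a dense open subset $j:\Pi^\circ\to\Pi$. For such a sheaf $\cL$, put
\[
\IC(\cL)=(j_{!*}\cL[N])[-N].
\]
This complex is pure of weight $0$, has no cohomology in negative degrees, and satisfies $\cH^0\IC(\cL)=j_*\cL$.

\begin{lemma}\label{lem:restriction}
Let $H\subset\Pi$ be a smooth irreducible divisor. Let $\cL$ and $\cL'$ be permutation local systems on dense open subsets of $\Pi$ and $H$, with $\cL$ defined at the generic point of $H$. Then $\IC(\cL)|_H$ is normalized perverse. Every surjection $\cL|_H\to\cL'$ at the generic point extends uniquely to a morphism $\IC(\cL)|_H\to\IC(\cL')$, and this morphism is an epimorphism.
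\end{lemma}
\begin{proof}
The first assertion is \cite[4.1.12]{BBD}. The restriction has weights $\le0$, and is generically pure of weight $0$. By \cite[5.3.5, 5.3.11]{BBD}, its quotient of weight $0$ is the direct sum of $\IC(\cL|_H)$ and a summand with smaller support. This gives the extension. It is unique and surjective because $\IC(\cL')$ has no nonzero subobject or quotient with smaller support.
\end{proof}

\begin{lemma}\label{lem:lefschetz}
Let $A$ be normalized perverse on $\PP^N$, and let $\Lambda\subset\PP^N$ be any linear subspace of dimension at least $i$. Then $H^i(\PP^N,A)\to H^i(\Lambda,A)$ is injective.
\end{lemma}
\begin{proof}
Suppose only that $A[N]\in{}^pD^{\ge0}$, and let $H$ be a hyperplane. By Artin vanishing, $H^i_c(\PP^N\smallsetminus H,A)=0$ for $i<N$, so restriction to $H$ is injective in these degrees. Moreover $A|_H[N-1]\in{}^pD^{\ge0}$ by \cite[4.1.10]{BBD}. We conclude by induction on $N$.
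\end{proof}

\subsection{Residue data}

We fix a smooth projective geometrically connected curve $B$ of genus $g$ over $\FF_q$, coordinates $X_0,\dots,X_n$ on $\PP^n$, and the point $o=(1:0:\dots:0)$. The following data will be attached to Brauer classes in Section \ref{ss:proof}.

\begin{hyp}\label{hyp}
Let $\Delta\subset\PP^n\times B$ be the zero scheme of a section $f$ of $\cO(\kappa)\boxtimes M$, where $\kappa\ge1$ and $M$ is a line bundle on $B$. Suppose that $\Delta$ contains no fiber $\PP^n\times\{b\}$. Let $B^\circ\subset B$ be a dense affine open subset. Let $\Delta^\circ\subset\Delta$ be a dense open subset, defined over $B^\circ$ by the nonvanishing of a form $f_1$ divisible by $X_0$. Let $\tD\to\Delta^\circ$ be finite, \'etale and surjective. We assume:
\begin{enumerate}
\item $\Delta^\circ$ is smooth over $B^\circ$, and $\Delta^\circ_b$ is dense in $\Delta_b$ for all $b\in B^\circ$.
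\item The preimage in $\tD$ of each connected component of $\Delta^\circ$ has nonempty, geometrically irreducible fibers over $B^\circ$.
\item For $b\in B^\circ$ we have $o\notin\Delta_b$, and a general line through $o$ meets $\Delta_b$ in $\kappa$ distinct points of $\Delta_b^\circ$.
\end{enumerate}
Let $O\subset\PP^n\times B^\circ$ be the open set of pairs $(y,b)$ such that $y\notin\Delta_b\cup\{o\}$ and the line $\overline{oy}$ is as in (3). Let $T\to O$ be the finite \'etale cover parametrizing lifts to $\tD$ of all $\kappa$ intersection points. We further assume:
\begin{enumerate}
\item[(4)] A connected component $S\subset T$ is given, with geometrically irreducible fibers over $B^\circ$.
\end{enumerate}
\end{hyp}

Until Section \ref{sec:points}, all constants depend only on these data.

\subsection{The space of liftings}

Let $L$ be a line bundle of degree $d$ on $B_\kk$, and let $\Pi_L$ be the projective space of nonzero vectors $x=(x_0,\dots,x_n)\in H^0(B_\kk,L)^{n+1}$ up to scalars. We allow \emph{base points}, that is, common zeros of the $x_h$. For an effective divisor $D$, we view $\Pi_{L(-D)}$ as a linear subspace of $\Pi_L$.

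\begin{definition}
Suppose that $f(x)\in H^0(L^\kappa\otimes M)$ is nonzero, and let $E(x)$ be its divisor. A point $z$ of $E(x)$ is \emph{good} if it is a simple zero, $x(z)\ne0$, and $(x(z),z)\in\Delta^\circ$. Otherwise it is \emph{bad}. Let $w(x)$ be the sum of the multiplicities in $E(x)$ of the bad points, and put $w(x)=\infty$ if $f(x)=0$.

We call $x$ \emph{good} if $w(x)=0$. A \emph{lifting} of a good $x$ is a lift of the morphism $E(x)\to\Delta^\circ$ to $\tD$.
\end{definition}

\begin{lemma}\label{lem:bad}
If $1\le u\le d-2g$, then the locus $\{w\ge u\}$ has codimension at least $u/2\kappa$ in $\Pi_L$.
\end{lemma}
\begin{proof}
If $w(x)\ge u$, there is a divisor $D=\sum\nu_zz$ of degree $u$ or $u+1$ such that at each of its points one of the following holds:
\begin{enumerate}
\item $\nu_z=1$, and either $x(z)=0$ or $(x(z),z)\in\Delta\smallsetminus\Delta^\circ$;
\item $\nu_z\ge2$, and $f(x)$ vanishes to order at least $\nu_z$ at $z$.
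\end{enumerate}
Each condition has codimension at least $2$ in the total space over $B$ of the bundle of jets of length $\nu_z$. For (2), this uses the smoothness of $\Delta^\circ$ over $B^\circ$.

Condition (2) also has codimension at least $\nu_z/\kappa$ in each fiber. Indeed, after a linear change of coordinates, $f$ is near $z$ a unit times a monic polynomial of degree $\kappa$ in one variable. Fix the other variables as power series. The remaining one must agree with one of the $\kappa$ roots to order $\nu_z/\kappa$, so its first $\lceil\nu_z/\kappa\rceil$ coefficients take finitely many values.

Since $\deg D\le d-2g+1$, the jets of $x$ along $D$ are arbitrary. Letting the points $z$ move, we find codimension at least $\sum_z\max(1,\nu_z/\kappa-1)\ge u/2\kappa$.
\end{proof}

\begin{remark}\label{rem:good}
Impose linear conditions on $x|_D$, where $\deg D\le d-2g-1$, which do not force $f(x)$ to vanish at any point of $D$. The same count with $u=1$ shows that the general solution is good.
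\end{remark}

For $d\ge2g+1$, the good $x$ form a dense open subset $\Pi_L^\circ$, and their liftings form a finite \'etale cover $Y_L\to\Pi_L^\circ$. Let $\cL_L$ be its permutation local system, and put
\[
F_L=\IC(\cL_L).
\]
If $V_L$ is the normalization of $\Pi_L$ in $Y_L$, then $F_L$ is the direct image of the intersection complex of $V_L$.

\section{Attaching lines}\label{sec:lines}

The subspace $\Pi_{L(-b)}\subset\Pi_L$ has codimension $n+1$. We reach it through a flag of hyperplanes, so that Lemma \ref{lem:restriction} applies, and we do so at several points at once.

\subsection{The restriction maps}\label{ss:maps}

\begin{notation}\label{not:sites}
Put $e=\kappa+2$ and $c_1=2g+e+\kappa e+6\kappa+3$. Fix $i\ge0$, distinct points $b_0,\dots,b_i\in B^\circ(\kk)$, and $L$ of degree $d\ge c_1(i+1)$.

For $a=(a_0,\dots,a_i)$ with $0\le a_j\le n+1$, let $\Pi_a\subset\Pi_L$ be the subspace on which, for each $j$, the first $a_j$ of the sections $x_1,\dots,x_n,x_0$ vanish at $b_j$. Thus $a_j=n$ says that $x(b_j)$ is a multiple of $o$, and $a_j=n+1$ says that $b_j$ is a base point.

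Let $D_a$ be the sum of the $b_j$ with $a_j=n+1$. Then $\Pi_a\subset\Pi_{L(-D_a)}$, and $\Pi_a$ meets $\Pi^\circ_{L(-D_a)}$ by Remark \ref{rem:good}. Let $\cL_a$ be the restriction of $\cL_{L(-D_a)}$, and put $F_a=\IC(\cL_a)$ on $\Pi_a$. We write $1_j$ for the $j$-th unit vector.
\end{notation}

Suppose $a_j\le n$, and consider the hyperplane $H=\Pi_{a+1_j}\subset\Pi_a$. We define
\[
\rho_j:F_a|_H\longrightarrow F_{a+1_j}
\]
by giving it at the generic point of $H$ and applying Lemma \ref{lem:restriction}.

If $a_j<n$, then $\cL_{a+1_j}=\cL_a|_H$, and we take the identity.

Let $a_j=n$. Put $b=b_j$, and choose a local parameter $t$ and trivializations of $L$ and $M$ at $b$. We can write $x=\varepsilon o+tx'(t)$, where $\varepsilon=0$ is an equation of $H$. Substituting $t=\varepsilon z$ gives
\[
\varepsilon^{-\kappa}f(x)\equiv f_b\bigl(o+zx'(0)\bigr)\pmod\varepsilon .
\]
At a general point of $H$ we have $(y,b)\in O$, where $y=[x'(0)]$. The right side then has $\kappa$ simple roots, corresponding to $\overline{oy}\cap\Delta_b$. Geometrically, the line $\overline{oy}$ splits off at $b$.

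By Hensel's lemma, the $\kappa$ zeros of $f(x)$ near $b$, with their images in $\Delta^\circ$, extend to an \'etale cover across the generic point of $H$. Hence so does the cover of liftings. Its fiber there consists of the pairs $(\lambda,s)$, where $\lambda$ is a lifting of $x'$ and $s\in T_{(y,b)}$. We define $\rho_j$ by the surjection
\begin{equation}\label{equ:trace}
(\rho_j\varphi)(\lambda)=\sum_{s\in S_{(y,b)}}\varphi(\lambda,s).
\end{equation}

\subsection{Local product structure}

Consider the subspace $\Pi_{L(-e\sum b_j)}$, which lies in every $\Pi_a$. Apply Lemma \ref{lem:bad} to the bundle $L(-e\sum b_j)$ with $u=2\kappa(i+1)$. We obtain a linear subspace
\[
\Lambda\subset\Pi_{L(-e\sum b_j)},\qquad\dim\Lambda=i,
\]
on which the function $w$ of that bundle is less than $u$.

\begin{proposition}\label{prop:product}
Let $\bar x\in\Lambda(\kk)$. \'Etale locally at $\bar x$, after passing to the cone over $\Pi_L$, there is a smooth morphism to a product $G_0\times\dots\times G_r$ of smooth varieties, with $r\ge i$, such that:
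\begin{enumerate}
\item For $j\le i$, the coordinates of $x(b_j)$ are functions on $G_j$. They define smooth subvarieties $G_j=G_{j,0}\supset\dots\supset G_{j,n+1}$.
\item There are intersection complexes of nonzero permutation local systems, $F_{j,a_j}$ on $G_{j,a_j}$ and $F'$ on $\prod_{h>i}G_h$, such that every $F_a$ is the pull-back of $F_{0,a_0}\boxtimes\dots\boxtimes F_{i,a_i}\boxtimes F'$.
\item The map $\rho_j$ is induced by an epimorphism $F_{j,a_j}|_{G_{j,a_j+1}}\to F_{j,a_j+1}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $b_{i+1},\dots,b_r$ be the bad points of $\bar x\in\Pi_L$ other than $b_0,\dots,b_i$, and put $\mu_h=\ord_{b_h}f(\bar x)$. By the choice of $\Lambda$,
\begin{equation}\label{equ:length}
\sum_{h=0}^r(\mu_h+2)\le 3u+(\kappa e+3)(i+1)\le d-2g.
\end{equation}
Let $G_h$ be the scheme of pairs $(E,\xi)$, where $E$ is an effective divisor of degree $\mu_h$ on $B$, and $\xi\in H^0(L|_{E+2b_h})^{n+1}$ satisfies $f(\xi)|_E=0$.

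Consider the scheme of tuples $(x,E_0,\dots,E_r)$ with $\deg E_h=\mu_h$ and $f(x)|_{E_h}=0$. At $(\bar x,\mu_0b_0,\dots,\mu_rb_r)$ it is \'etale over $H^0(L)^{n+1}$, since $\mu_hb_h$ is disjoint from the rest of $E(\bar x)$. Its morphism to $\prod G_h$ is a base change of the restriction map
\[
H^0(L)^{n+1}\longrightarrow\bigoplus_hH^0(L|_{E_h+2b_h})^{n+1},
\]
regarded as a map of vector bundles over the space of the $E_h$. This map is surjective near our point by \eqref{equ:length}. So the morphism is smooth there. The $G_h$ and $G_{j,a_j}$ are smooth at the image point because their preimages are. This proves (1).

Near $\bar x$, the divisor $E(x)-\sum E_h$ consists of good points. Its lifts form an \'etale cover, which is locally constant. A lifting of $x$ consists of such a lift and a lift of each $E_h$, and the lifts of $E_h$ depend only on the point of $G_h$. When $a_j=n+1$, the same holds with $E_j-\kappa b_j$ and $\xi/t$ in place of $E_j$ and $\xi$. Thus $\cL_a$ is the pull-back of an exterior product; we absorb the constant factor into $F'$. Intermediate extension commutes with smooth pull-back and exterior products, which gives (2).

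Formula \eqref{equ:trace} involves only the lifts of $E_j$ and $\xi|_{2b_j}$. So (3) holds at the generic point, and hence everywhere by the uniqueness in Lemma \ref{lem:restriction}.
\end{proof}

\subsection{Monodromy near a base point of high order}

The map \eqref{equ:trace} usually has a large kernel at the generic point. The next result shows that this kernel disappears at a base point of order $e$.

\begin{proposition}\label{prop:injective}
Suppose that all entries of $a$ are at most $n$. For every $j$ and every $\bar x\in\Lambda(\kk)$, the map $\rho_j:\cH^0(F_a)_{\bar x}\to\cH^0(F_{a+1_j})_{\bar x}$ is injective.
\end{proposition}
\begin{proof}
Let $H=\Pi_{a+1_j}$. A section of $\cH^0(F_a)$ on a connected \'etale open set vanishes if one of its germs does. When $a_j<n$, the map $\rho_j$ is an isomorphism at the general point of $H$, and the statement follows.

Assume $a_j=n$, and put $b=b_j$. By the same observation, we may replace $\bar x$ by a general point of the linear space of those $x\in\Pi_a$ which vanish to order $e$ at $b$. Then $\bar x=t^e\bar x'$, where $\bar x'$ is good and $y=\bar x'(0)$ satisfies $f_b(y)\ne0$.

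For $x$ near $\bar x$, call the $\kappa e$ zeros of $f(x)$ near $b$ the \emph{cluster}. Let $\Gamma$ be the fundamental group of the good locus in the strict henselization of $\Pi_a$ at $\bar x$. An element of $\cH^0(F_a)_{\bar x}$ is a $\Gamma$-invariant function on liftings. The group $\Gamma$ acts trivially on the zeros outside the cluster and on their lifts.

\medskip\noindent
{\bf Step 1. Rescaling.}
For $0\le h<e$, choose $\sigma_h\in H^0(L)$ which vanishes at the other points $b_l$ and satisfies $\sigma_h\equiv t^h\pmod{t^{e+1}}$. Given a polynomial vector $\psi(z)=yz^e+\sum_{h<e}\psi_hz^h$ over a field $k'\supset\kk$, set
\[
x_\psi=\bar x+\sum_{h<e}\varepsilon^{e-h}\psi_h\sigma_h .
\]
This is a $k'[[\varepsilon]]$-point centered at $\bar x$, and
\begin{equation}\label{equ:rescale}
\varepsilon^{-e}x_\psi(\varepsilon z)\equiv\psi(z)\pmod\varepsilon .
\end{equation}
It lies in $\Pi_a$ if $\psi_0$ is a multiple of $o$, and in $H$ if $\psi_0=0$.

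Call a polynomial vector \emph{good} if its composite with $f_b$ has simple roots, at which the vector is nonzero and lies over $\Delta_b^\circ$. If $\psi$ is good, Hensel's lemma identifies the cluster of $x_\psi$ and its lifts with the roots of $f_b(\psi)$ and their lifts to $\tD_b$. The Galois group of $k'((\varepsilon))$ acts on them through that of $k'$.

\medskip\noindent
{\bf Step 2. Changing the lifts at $\kappa$ points.}
Prescribe $\kappa$ connected components of $\Delta^\circ$, possibly with repetitions. Consider ordered $\kappa$-tuples of distinct points of the cluster lying on these components, each point being equipped with a lift. We claim that $\Gamma$ acts transitively on such tuples.

Let $\cB$ be the affine space of the $\psi$ with $\psi_0\in\kk\cdot o$. Since $e\ge3$, the first jet of $\psi$ at any $z\ne0$ is arbitrary. So the generic $\psi$ is good, as in Lemma \ref{lem:bad}. Consider the variety of tuples
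\[
(\psi,z_1,\dots,z_\kappa,\tilde p_1,\dots,\tilde p_\kappa),
\]
where the $z_h$ are distinct and nonzero, $\tilde p_h\in\tD_b$ lies over the $h$-th prescribed component, and $\psi(z_h)$ is a multiple of the image of $\tilde p_h$ in $\PP^n$. As $e\ge\kappa+1$, this is an affine space bundle over the space of the $z_h$ and $\tilde p_h$. The latter is irreducible by Hypothesis \ref{hyp}(2). Hence the generic fiber over $\cB$ consists of at most one Galois orbit. Step 1 with $k'=\kk(\cB)$ proves the claim.

\medskip\noindent
{\bf Step 3. Moving the line with the rest fixed.}
Let $\Gamma_H$ be the fundamental group of the open subset of the strict henselization of $H$ at $\bar x$ on which the pairs $(\lambda,s)$ of Section \ref{ss:maps} are defined. We claim that $\Gamma_H$ has a subgroup which fixes every $\lambda$ and acts transitively on the fiber of $S$.

Let $\cB'$ be the affine space of vectors $\psi'=yz^{e-1}+\cdots$ of degree $e-1\ge2$. Its general member is good. Let $Z$ be the variety of triples $(\psi',c,s)$ with $c\in\A^1$ and $s\in S_b$ lying over $[\psi'(c)]$. Then $Z\times_{\cB'}Z$ is \'etale over $\cB'\times\A^2$, so the locus $c\ne c'$ is dense in it. The values of $\psi'$ at two distinct points are arbitrary, and $S_b$ is irreducible, so this locus is irreducible. Therefore the general fiber of $Z\to\cB'$ is nonempty and irreducible.

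Fix a general $\psi'\in\cB'(\kk)$, and take $k'=\kk(c)$ and $\psi(z)=z\psi'(z+c)$. Then $x_\psi=tx'$ lies in $H$, and $[x'(0)]=[\psi'(c)]$. Thus the Galois group of $k'((\varepsilon))$ is transitive on the fiber of $S$. On the other hand, by \eqref{equ:rescale} the zeros of $f(x')$ near $b$ correspond to the roots of $f_b(\psi'(z+c))$. These are $k'$-rational, and their images are $\kk$-points of $\Delta^\circ_b$. So all liftings $\lambda$ are rational over $k'((\varepsilon))$. This proves the claim.

\medskip\noindent
{\bf Step 4. Conclusion.}
Let $\varphi$ be a $\Gamma$-invariant function with $\rho_j\varphi=0$. Choose a base point which specializes to the generic point of the germ of $H$. The liftings are then pairs $(\lambda,s)$, where $s$ records the lifts at $\kappa$ distinguished points of the cluster.

The section $\varphi$ extends across the generic point of $H$, so it is also $\Gamma_H$-invariant. By Step 3, the value $\varphi(\lambda,s)$ is the same for all $s$ in the fiber of $S$. By \eqref{equ:trace} this value is zero. By Step 2, every lifting is $\Gamma$-conjugate to one with $s$ in the fiber of $S$. Hence $\varphi=0$.
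\end{proof}

\section{Stability}

\begin{thm}\label{thm:stability}
Assume Hypothesis \ref{hyp}, and let $\deg L\ge c_1(i+1)$. For general $b\in B(\kk)$, there is an injection
\[
H^i(\Pi_L,F_L)\hookrightarrow H^i(\Pi_{L(-b)},F_{L(-b)}).
\]
\end{thm}

\begin{proof}
For $b\in B^\circ(\kk)$, let $\rho_b$ be the map induced by the $n+1$ successive morphisms of Section \ref{ss:maps} at the single point $b$. We show that $\rho_b$ is injective for general $b$. Choose $b_0,\dots,b_i$ and $\Lambda$ as in Section \ref{sec:lines}. Write $H_a=H^i(\Pi_a,F_a)$, and denote again by $\rho_j:H_a\to H_{a+1_j}$ the induced maps. Let $U$ be an open neighborhood of $\Lambda$ covered by the charts of Proposition \ref{prop:product}.

\medskip\noindent
{\bf Step 1. The maps $\rho_j$ commute.}
Let $j\ne l$. By Proposition \ref{prop:product}, the restriction of $F_a$ to $U\cap\Pi_{a+1_j+1_l}$ is normalized perverse. Its two morphisms $\rho_j\rho_l$ and $\rho_l\rho_j$ to $F_{a+1_j+1_l}$ agree \'etale locally, so they agree on this open set. Thus the induced maps on $H^i$ agree after restriction to $\Lambda$. They are equal by Lemma \ref{lem:lefschetz}.

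\medskip\noindent
{\bf Step 2. If all entries of $a$ are at most $n$, then $\bigcap_j\ker\rho_j=0$ in $H_a$.}
Let $W=U\cap\Pi_{a+(1,\dots,1)}$. By Proposition \ref{prop:product} and Lemma \ref{lem:restriction}, the map
\[
F_a|_W\longrightarrow\bigoplus_{j=0}^iF_{a+1_j}|_W
\]
is a morphism of normalized perverse complexes. Let $N$, $I$ and $C$ be its kernel, image and cokernel. The target has weights $\le0$, and hence so does $C$ \cite[5.3.1]{BBD}.

Near $\bar x\in\Lambda$, let $N_j$ be the kernel of the epimorphism in Proposition \ref{prop:product}(3). By Proposition \ref{prop:injective}, this epimorphism is injective on the stalk of $\cH^0$ at the image of $\bar x$. So the stalk of $N_j$ there lies in degrees $\ge1$. The exterior product is exact, so $N$ is locally the pull-back of
\[
N_0\boxtimes\dots\boxtimes N_i\boxtimes F'.
\]
Therefore $N|_\Lambda$ lies in degrees $\ge i+1$, and $H^i(\Lambda,N)=0$.

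Put $A=\bigcap_j\ker\rho_j\subset H_a$; it is pure of weight $i$. By Lemma \ref{lem:lefschetz} and the vanishing just proved, $A$ injects into $H^i(\Lambda,I)$. It maps to zero in $\bigoplus_jH^i(\Lambda,F_{a+1_j})$. Hence it is a subquotient of $H^{i-1}(\Lambda,C)$, which has weights $\le i-1$ because $\Lambda$ is proper. So $A=0$.

\medskip\noindent
{\bf Step 3. We have $\bigcap_j\ker\rho_{b_j}=0$.}
Let $\eta\in H^i(\Pi_L,F_L)$ be nonzero. By Step 1 it has a well-defined image $\eta_a$ in each $H_a$. Starting from $a=0$, Step 2 lets us raise one entry at a time while keeping $\eta_a\ne0$, until some entry $a_j$ equals $n+1$. Then $\eta_a$ is an image of $\rho_{b_j}(\eta)$, so $\rho_{b_j}(\eta)\neq0$.

\medskip\noindent
{\bf Step 4. Varying the point.}
As $b$ varies, the flag at $b$ forms a flag of projective subbundles of $\Pi_L\times B^\circ$. The local systems and the map \eqref{equ:trace} are defined on dense open subsets of these total spaces. So Lemma \ref{lem:restriction} gives morphisms between their intersection complexes.

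By generic base change \cite[Th.\ finitude]{Del}, there is a dense open subset $B'\subset B^\circ$ over which these complexes restrict to the intersection complexes of the fibers, and have lisse direct images. By uniqueness, the morphisms restrict to those of Section \ref{ss:maps}. Thus the maps $\rho_b$, $b\in B'$, are the stalks of a morphism from a constant sheaf to a lisse sheaf. Their kernel is therefore independent of $b\in B'$. Choosing $b_0,\dots,b_i$ in $B'$, we conclude from Step 3 that it is zero.
\end{proof}

\section{Sums of Betti numbers}

Stability has to be complemented by a bound which is exponential in the degree.

\begin{proposition}\label{prop:total}
There is a constant $c_2$ such that $b(F_L)\le c_2^d$ and $b(F_L\otimes F_L)\le c_2^d$ for every $L$ of degree $d\ge2g+2$.
\end{proposition}

\begin{corollary}\label{cor:betti}
There is an integer $c$ such that $\dim H^i(\Pi_L,F_L)\le c^{i+1}$ for all $i\ge0$ and all $L$ of degree at least $2g+2$.
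\end{corollary}
\begin{proof}
By Theorem \ref{thm:stability} we may lower the degree until it is less than $c_1(i+1)$. Then apply Proposition \ref{prop:total}.
\end{proof}

\subsection{Reduction to Euler characteristics}

We measure sheaves by generic linear sections, as in \cite{Kat01, SFFK}, but need constants which are only exponential in the dimension. We use the theorem of Gabber and Loeser that a perverse sheaf on a torus has nonnegative Euler characteristic \cite[3.4.4]{GL}.

\begin{lemma}\label{lem:complexity}
Let $j:\cU\to\PP^m$ be an affine open subset, $\cE$ a local system on $\cU$, and $P$ a perverse quotient of $j_!\cE[m]$. Assume that $|\chi_c(\cU\cap Z,\cE)|\le\Theta$ whenever $Z$ is a linear subspace with at most $2m+1$ hyperplanes removed. Then $b(P|_\Lambda)\le8^{m+1}\Theta$ for every linear subspace $\Lambda\subset\PP^m$.
\end{lemma}
\begin{proof}
We first bound $b(P)$. Let $Z$ be the torus obtained from a general $r$-plane by removing $r+1$ general hyperplanes. The sheaves $P$, $j_!\cE[m]$ and the kernel of $j_!\cE[m]\to P$ all restrict to perverse sheaves on $Z$, after the same shift. So $|\chi_c(Z,P)|\le\Theta$ by the theorem just quoted. A general $r$-plane is a disjoint union of fewer than $2^{r+1}$ such tori. Hence the Euler characteristic of $P$ on it has absolute value at most $2^{r+1}\Theta$.

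For a general hyperplane $H$, the weak Lefschetz theorem and its dual bound the cohomology of $P$ in nonzero degrees by $2b(P|_H)$. Thus $b(P)\le|\chi(P)|+4b(P|_H)$. By induction $b(P)\le4^{m+1}\Theta$. So far we have removed at most $m+1$ hyperplanes.

Now write $\Lambda=H_1\cap\dots\cap H_s$ with $s\le m$. For $I\subset\{1,\dots,s\}$, let $P_I$ be the extension by zero of $P$ from the complement of $\bigcup_{h\in I}H_h$. This operation is exact on perverse sheaves. So the bound just proved applies to $P_I$, with $\cU\smallsetminus\bigcup_{h\in I}H_h$ in place of $\cU$. Since $P|_\Lambda$ is an iterated cone of the $2^s$ complexes $P_I$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:total}}

We use the bound of Adolphson and Sperber \cite[Theorem 5.27]{AS}; see also \cite{Kat01}. If $Z\subset\A^m$ is defined by $r$ equations of degree at most $D$, then
\begin{equation}\label{equ:AS}
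|\chi_c(Z)|\le2^r\binom{m+r}{r}(D+1)^m .
\end{equation}
This is exponential in $d$ when $m,r=O(d)$ and $D=O(1)$. We describe an open subset of $Y_L$ by such equations.

Fix a nonconstant regular function $\tau$ on $B^\circ$, viewed as a map $B\to\PP^1$, and a basis $\omega_1,\dots,\omega_v$ of $\cO(\tau^{-1}\A^1)$ over $\kk[\tau]$. Embed the affine variety $\tD$ in an affine space, so that $\tau$, the $\omega_l$ and the $X_h/X_0$ are among the coordinates.

Given $L$, choose an injection $L\to\tau^*\cO(d')$ whose cokernel has length at most $g+\deg\tau$. Then
\[
x_h=\sum_lx_{h,l}(\tau)\,\omega_l ,
\]
where the $x_{h,l}$ are polynomials of degree $O(d)$ whose coefficients are linear forms in $x$. Let $\Sigma$ be the union of $B\smallsetminus B^\circ$ and the support of the cokernel. It is nonempty and has bounded cardinality.

Let $\Pi^\flat\subset\Pi_L^\circ$ be the locus where $E(x)$ avoids $\Sigma$ and $\tau$ is injective on $E(x)$. It is nonempty: the pairs of distinct points identified by $\tau$ move in at most one dimension, and each pair imposes two conditions. It is also affine. Indeed, inside the affine open set where $f(x)$ is nonzero along $\Sigma$, it is defined by the nonvanishing of the discriminant of $\tau$ on $E(x)$ and of the norm of $f_1(x)$ from $E(x)$.

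Put $\nu=\kappa d+\deg M$, and suppose that $f(x)$ is nonzero along $\Sigma$. To say that $x\in\Pi^\flat$ and to give a lifting of $x$ is the same as to give
\begin{enumerate}
\item a monic separable polynomial $\Phi\in\kk[s]$ of degree $\nu$;
\item a point $z\in\tD(\kk[s]/\Phi)$ such that $\tau(z)=s$, the element $x_0(z)$ is invertible, and $x_h(z)=(X_h/X_0)(z)\cdot x_0(z)$ for all $h$.
\end{enumerate}
Indeed, such data produce $\nu$ distinct zeros of $f(x)$, hence all of them.

Take as unknowns the coordinates of $x$ and the coefficients of the following polynomials: $\Phi$, the coordinates of $z$, the inverse of $\Phi'\cdot x_0(z)$ modulo $\Phi$, and the quotients by $\Phi$ in the above congruences. We obtain a bounded number of identities between polynomials in $s$ of degree $O(d)$. They amount to $O(d)$ equations of bounded degree in $O(d)$ unknowns. Each nonvanishing condition on $x$ costs one more unknown and one more equation.

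Over an affine chart of $\Pi_L$, the cover $Y_L|_{\Pi^\flat}$ maps bijectively onto the scheme so defined, and therefore has the same $\chi_c$. By \eqref{equ:AS}, this Euler characteristic is at most exponential in $d$. The bound persists when we impose $O(d)$ linear equations and inequations on $x$. It also holds for the product of two such covers.

Write $\Pi_L=\PP^N$. Lemma \ref{lem:complexity} with $\cU=\Pi^\flat$ bounds $b(F_L)$. For the tensor product, decompose the diagonal of $\PP^N\times\PP^N$ into $N+1$ affine spaces, each linear in a chart $\A^N\times\A^N\subset\PP^{2N}$. Then apply Lemma \ref{lem:complexity} to the extension by zero of $F_L\boxtimes F_L$ from each chart. \qed

\section{Rational points}\label{sec:points}

\subsection{Vanishing of residues}

We will find points of $V_L$ over a finite field, but they need not lie over good sections. The next lemma shows that this does not matter.

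\begin{lemma}\label{lem:residue}
Assume Hypothesis \ref{hyp}. Let $\Omega=(\PP^n\times B)\smallsetminus\Delta$, let $m$ be prime to $p$, and let $\alpha\in\Br(\Omega)[m]$ have residue along $\Delta^\circ$ split by $\tD$. Let $L$ be defined over $\FF_Q$, and let $v\in V_L(\FF_Q)$ lie over $x\in\Pi_L(\FF_Q)$ with $f(x)\ne0$. Then $\alpha(x)=0$ in $\Br\FF_Q(B)$.
\end{lemma}
\begin{proof}
The Brauer group of a smooth projective curve over a finite field is zero. So it suffices to show that the residue of $\alpha(x)$ vanishes at each closed point $z$ of $E(x)$. Replacing $\FF_Q$ by the residue field of $z$, we may assume that $z$ is rational.

Lift $\alpha$ to $H^2(\Omega,\mu_m)$. Let $R$ be the spectrum of the henselian local ring of $V_L$ at $v$; it is normal and integral. Let $x_R$ be the universal section. The divisor $E(x_R)$ is finite over $R$. Let $E$ be its connected component through $z$, and let $\cC\subset B\times R$ be the complement of the other components. Then $x_R$ maps $\cC\smallsetminus E$ to $\Omega$. Since $E$ is proper over $R$, the trace map of the smooth curve $\pi:\cC\to R$ gives
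\[
H^2(\cC\smallsetminus E,\mu_m)\to H^3_E(\cC,\mu_m)\to H^3(R,R\pi_!\mu_m)\to H^1(R,\ZZ/m).
\]
Here cohomology is taken without extending scalars to $\kk$. Let $\beta$ be the image of $x_R^*\alpha$. Its formation commutes with base change. At the closed point and at the generic point of $R$, it is up to sign the sum of the corestrictions of the residues along $E$.

The generic point of $R$ lies in $Y_L$. There the section meets $\Delta^\circ$ transversally, and each intersection point lifts to $\tD$ over its own residue field. So all residues vanish, and $\beta$ is generically zero. As $R$ is normal, $\beta=0$. Restricting to the closed point, we see that the residue at $z$ vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:brauer}}\label{ss:proof}

We may assume $\epsilon<1$.

\medskip\noindent
{\bf Step 1. Reduction to order prime to $p$.}
Suppose that $p^s$ kills the $p$-primary parts of the $\alpha_j$. Raising the coordinates to the power $p^s$ gives a dominant map $\PP^n_{K^{1/p^s}}\to\PP^n_K$. On function fields it is the inclusion $K(\PP^n)\subset K(\PP^n)^{1/p^s}$, which kills all $p^s$-torsion Brauer classes. Since $K^{1/p^s}/K$ is finite, we may assume that all $\alpha_j$ are killed by an integer $m$ prime to $p$.

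\medskip\noindent
{\bf Step 2. Construction of the residue data.}
Choose a nonempty hypersurface in $\PP^n_K$ containing the ramification of the $\alpha_j$. After a finite extension of $K$, all components of its reduction $\Delta_K$ are geometrically integral. Over a dense smooth open subset of each component, choose a finite \'etale cover splitting all the residues. After another extension, we may replace each cover by a geometrically irreducible component. Their disjoint union is $\tD_K\to\Delta_K^\circ$.

A general line meets $\Delta_K$ transversally in $\Delta_K^\circ$, and $\PP^n(\kk)$ is Zariski dense in $\PP^n_{\overline K}$. So after enlarging the constants and making a general constant change of coordinates, Hypothesis \ref{hyp}(3) holds over $K$, and $X_0$ vanishes on no component of $\Delta_K$. Shrink $\Delta_K^\circ$ to the form required in Hypothesis \ref{hyp}. After a further extension, $T_K$ has a geometrically irreducible component $S_K$.

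Write $K=\FF_q(B)$. The $\alpha_j$ ramify along finitely many fibers $\PP^n\times\{z\}$. Adjoining the $m$-th root of a function with simple zeros at these points $z$ kills the residues there. All properties obtained so far survive finite extensions of $K$. We may thus also assume that $B(\FF_q)\neq\emptyset$.

Let $\Delta$ be the closure of $\Delta_K$. Spreading out over a small $B^\circ$ gives Hypothesis \ref{hyp}. By purity \cite[6.1]{Gro}, the $\alpha_j$ lie in $\Br(\Omega)[m]$, so Lemma \ref{lem:residue} applies to them.

\medskip\noindent
{\bf Step 3. The trace formula.}
Let $c_2$ and $c$ be as in Proposition \ref{prop:total} and Corollary \ref{cor:betti}, and put $\delta=\epsilon/4$. Choose a power $Q$ of $q^{c!}$ so large that
\[
\sum_{i\ge1}c^{i+1}Q^{-i/2}\le\tfrac12\qquad\text{and}\qquad c_2<Q^{\delta}.
\]
Set $K'=\FF_Q(B)$. Let $L$ be a line bundle of degree $d\ge2g+2$ defined over $\FF_q$, and put $N=\dim\Pi_L=(n+1)(d+1-g)-1$.

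For $x\in\Pi_L(\FF_Q)$, let $\theta(x)$ be the trace of Frobenius on the stalk of $F_L$. For a pure perverse sheaf of weight zero, duality conjugates the trace function \cite[Lemma 1.8.1]{Kat05}. Since $\cL_L$ is self-dual, $\theta$ is real.

The space $H^{2N}(\Pi_L,F_L)$ has a basis indexed by the geometric components of $Y_L$. There are at most $c$ of these, so each is defined over $\FF_Q$, and Frobenius acts on this space by $Q^N$. By duality, $H^{2N-i}(\Pi_L,F_L)$ has dimension at most $c^{i+1}$, and it has weight $2N-i$. The trace formula gives
\[
\sum_x\theta(x)\ge\tfrac12Q^N .
\]

The support of $\cH^s(F_L)$ has dimension at most $N-s$. Hence $F_L\otimes F_L$ has no global cohomology in degrees above $2N$. It has weights $\le0$, so Proposition \ref{prop:total} gives
\[
\sum_x\theta(x)^2\le c_2^d\,Q^N .
\]
By the Cauchy--Schwarz inequality, $\theta(x)\ne0$ for at least $Q^N/(4c_2^d)$ points $x$. For $d\gg0$ this exceeds $2Q^{(n+1-\delta)d}$. Since $F_L$ is a direct image from $V_L$, every such $x$ is the image of a point of $V_L(\FF_Q)$.

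\medskip\noindent
{\bf Step 4. Conclusion.}
Let $h$ be a nonzero form over $K'$ divisible by $f$. View $H^0(B_{\FF_Q},L)$ as a subset of $K'$ with $Q^{d+1-g}$ elements. By the Schwartz--Zippel bound, $h$ vanishes at no more than $\deg h\cdot Q^{n(d+1-g)}$ points of $\Pi_L(\FF_Q)$. So for $d\gg0$, at least $Q^{(n+1-\delta)d}$ of the points found in Step 3 satisfy $h(x)\ne0$. By Lemma \ref{lem:residue}, all $\alpha_j$ vanish at them. The field $K'$ does not depend on $h$, so this proves (1).

For (2), note that there are $O(Q^s)$ effective divisors of degree $s$ on $B_{\FF_Q}$. Hence only $O(Q^{(n+1-2n\delta)d})$ points of $\Pi_L(\FF_Q)$ have a base divisor of degree at least $2\delta d$, and we may discard them. The remaining ones map to points of $\PP^n(K')$ of height at most $d$, with fibers of size $O(Q^{2\delta d})$. This leaves at least $Q^{(n+1-4\delta)d}$ points for $d\gg0$. \qed

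\subsection{Proof of Theorem \ref{thm:main}}

After a finite extension, choose a dominant rational map $\PP^n_K\dashrightarrow Z$ with $n\ge1$. Pulling back, we may assume that $Z$ is open in $\PP^n_K$. Each quadric factor of the generic fiber contains a smooth conic. Let $\alpha_1,\dots,\alpha_r$ be the Brauer classes of these conics and of the Severi--Brauer factors.

Let $K'$ be as in Theorem \ref{thm:brauer}. For a Zariski dense set of $x\in Z(K')$, every factor of the fiber $X_x$ is a Severi--Brauer variety or a smooth quadric with a $K'$-point. Such a fiber is $K'$-rational, so its $K'$-points are dense in it. Hence $X(K')$ is dense. \qed

\end{document}
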